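\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{{\bf Z}}
\newcommand{\QQ}{{\bf Q}}
\newcommand{\RR}{{\bf R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\cB}{{\cal B}}
\newcommand{\cO}{{\cal O}}
\newcommand{\m}{{\mathfrak m}}
\DeclareMathOperator{\Fract}{Fract}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\GK}{GKdim}
\newcommand{\sect}[1]{\begin{center}{\bf #1}\end{center}}
\newcommand{\st}[1]{\par\medskip\noindent{\bf #1}}
\begin{document}

\begin{center}
{\bf\large Skew fields commensurable with\\
skew fields of twisted rational functions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

Let $D$ be the skew field of fractions of a quantum torus which, up to
isogeny, has no tensor factor of rank one or two. It is proved that every
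skew field commensurable with $D$ is Morita equivalent to a crossed product of
a skew field of twisted rational functions with a finite group. For a large
class of multiparameter tori, every finite extension of $D$ is obtained by
adjoining roots of the variables. For these parameters the quantum
Gelfand--Kirillov conjecture therefore holds for every finitely generated
domain of dimension $n$ that contains the quantum affine $n$-space.

\sect{1. INTRODUCTION}

The field $k$ is algebraically closed of characteristic zero. All algebras,
maps and bimodules are over $k$. Let $Q=(q_{ij})$ be an $n\times n$ matrix with
$q_{ij}q_{ji}=q_{ii}=1$. The algebra of twisted polynomials $A_Q$ has generators
$x_1,\dots,x_n$ and relations $x_ix_j=q_{ij}x_jx_i$. Its skew field of
fractions $D$ is a {\it skew field of twisted rational functions}.

Put $\La=\Z^n\subset L=\QQ^n$, with standard basis $e_1,\dots,e_n$. As $k^*$ is
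divisible, we can choose an alternating bicharacter $\eps:L\times L\to k^*$ with
$\eps(e_i,e_j)^2=q_{ij}$. We multiply monomials by the rule
$$x^\la x^\mu=\eps(\la,\mu)x^{\la+\mu},\qquad x^{e_i}=x_i .$$
Put $\chi=\eps^2$ and $\sigma_\la={\rm Ad}\,x^\la$, so that
$\sigma_\la(x^\mu)=\chi(\la,\mu)x^\mu$. For a subgroup $H\subset L$ let $T_H$ be
the span of the $x^\la$, $\la\in H$. The {\it quantum torus} is $T=T_\La$.
A {\it lattice} in a rational vector space always has full rank.

The quotient $\Gamma$ of $k^*$ by the roots of unity is a $\QQ$-vector space,
and $\chi$ induces an alternating $\QQ$-bilinear form
$\omega:L\times L\to\Gamma$. Orthogonality, nondegeneracy and isometries refer
to $\omega$. Two matrices are {\it isogenous} if their spaces $(L,\omega)$ are
isometric.

\st{Definition 1.1.} A {\it factor} of $Q$ is a subspace $U\subset L$ which has
an orthogonal direct complement. The matrix $Q$ is {\it indecomposable} if its
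only factors are $0$ and $L$. It is {\it of higher rank} if it has no factor of
dimension $1$ or $2$.

\st{Definition 1.2.} A vector $a\in L$ is {\it thin} if
$\dim_\QQ\omega(a,L)=1$. We write $\Theta$ for the span of the thin vectors,
and put $C=\Theta^\perp$.

\st{Definition 1.3.} A skew field $E$ is {\it commensurable} with $D$ if $D$
embeds in some $M_r(E)$ in such a way that $M_r(E)$ has finite left or right
dimension over $D$.

\medskip
Finite extensions of $D$ are commensurable with $D$. So are skew subfields $E$
of finite index, through $D\subset\End_E(D)$.

Panov [P] proved that $\Fract(R)$ is a skew field of twisted rational functions
when $R$ is pure $Q$-solvable. Cauchon [C] proved this for the prime quotients
of a large class of iterated skew polynomial rings, and Futorny and Hartwig [FH]
for $U_q({\mathfrak{gl}}_N)$. These proofs start from a presentation of the
algebra. The birational classification of algebras with no given presentation
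is the subject of Artin's conjecture [Ar] already in dimension two. Fixed fields
of finite groups have been studied as a test of that conjecture [SV], [F].

The Main Theorem (Section 5) describes all skew fields commensurable with $D$
when $Q$ is of higher rank. Each of them differs from a skew field of twisted
rational functions only by a finite group of isometries of $\omega$.
In particular, let $Q$ be indecomposable and without thin vectors, $n\ge3$.
Then the following holds.

\begin{quote}
{\it If $R$ is a finitely generated domain containing $A_Q$ and
$\GK R<n+1$, then $\Fract(R)$ is a skew field of twisted rational functions.}
\end{quote}

\noindent
Here $R$ need not be solvable, pure or Noetherian, and need not have a monomial
basis. The hypothesis on $Q$ holds when the $q_{ij}$, $i<j$, are independent,
and it can hold with only two parameters (Section 6). The commutative
counterpart fails completely: by Noether normalization, every affine domain of
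dimension $n$ contains a polynomial ring in $n$ variables. We also solve
Noether's problem for all finite groups of automorphisms of a quantum torus of
higher rank.

One-parameter matrices are outside the scope of the theorem, since for them $L$
is an orthogonal sum of lines and planes.

\sect{2. ON HOLONOMIC ELEMENTS}

Fix an injective $\QQ$-linear map $v:L\to\RR$. Let $F$ consist of the series
$f=\sum_{\mu\in L}f_\mu x^\mu$ that have only finitely many nonzero terms with
$v(\mu)$ below any given bound. This is a skew field containing $D$. It is
complete for the valuation $v(f)=\min v(\supp f)$, and its residue field is $k$.

We shall also use a second quantum torus $T'$, with monomials $y^\mu$. The
objects attached to it are written $\La',L',\chi',\omega',D',F'$, and its
valuation is again written $v$. In this section $T'$ has rank $n$.

\st{Definition 2.1.} An element $u$ of a $T$--$T'$-bimodule is {\it holonomic}
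if the bimodule $TuT'$ has Gelfand--Kirillov dimension at most $n$.

\medskip
The holonomic elements form a subbimodule. Monomials are holonomic in $F$.
Counting elements of bounded degree gives the following property.

\begin{quote}
(E) If $u$ is holonomic and $H\subset\La\times\La'$ is a subgroup of rank
$n+1$, then the elements $x^\la uy^\mu$, $(\la,\mu)\in H$, are linearly
dependent over $k$.
\end{quote}

\st{Proposition 2.2.} {\it A $T$--$D'$-bimodule $V$ of finite dimension over
$D'$ is spanned over $D'$ by holonomic elements.}

\st{Proof.} Put ${\bf T}=T'\otimes T^{op}$ and ${\bf S}=D'\otimes T^{op}$.
An algebra of twisted polynomials in $2n$ variables is Auslander regular and
Cohen--Macaulay [GL]. So the $j$-th Ext from a finitely generated module to this
algebra has dimension at most $2n-j$. Inverting the variables commutes with Ext
and does not raise the dimension. Hence
$$\GK\Ext^n_{\bf T}(N,{\bf T})\le n$$
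for every finitely generated ${\bf T}$-module $N$.

Let $W=\Hom_{D'}(V,D')$, and let $N$ be the $T'$--$T$-subbimodule generated by a
$D'$-basis of $W$. The ring ${\bf S}$ is an Ore localization of ${\bf T}$, and
${\bf S}\otimes_{\bf T}N=W$. Therefore
$$\Ext^n_{\bf T}(N,{\bf T})\otimes_{T'}D'=\Ext^n_{\bf S}(W,{\bf S}).$$
It remains to identify the right side with $V$.

The ${\bf S}$-module $W\otimes_kT$ is free of finite rank. Its automorphisms
$\delta_i(w\otimes t)=wx_i\otimes x_i^{-1}t$ commute. They make it a free
$k[\Z^n]$-module on a $k$-basis of $W\otimes1$, with coinvariants $W$. So the
Koszul complex of the $\delta_i-1$ is a free ${\bf S}$-resolution of $W$.
We identify $\Hom_{\bf S}(W\otimes T,{\bf S})$ with $T\otimes V$, letting
$t\otimes u$ send $w\otimes s$ to $w(u)\otimes ts$. The transpose of $\delta_i$
is then $t\otimes u\mapsto tx_i^{-1}\otimes x_iu$. The top cohomology of the dual
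complex is the space of coinvariants, which is $T\otimes_TV=V$. $\Box$

\st{Theorem 2.3.} {\it Let $\omega$ be nondegenerate and let $f\in F$ be
holonomic over $T$. Then $\supp f$ lies in finitely many cosets of
$\La\cap\Theta$. In particular, if there are no thin vectors, $f$ is a finite
sum.}

\st{Proof.} 1) Apply (E) to the group generated by $\La\times0$ and
$(e_i,-e_i)$. We obtain relations
$$\sum_{b\in S_i}x^b\,p_{ib}(\sigma_{e_i})f=0,\qquad i=1,\dots,n,\eqno(2.1)$$
where $S_i\subset\La$ is finite and nonempty, and the $p_{ib}$ are nonzero
Laurent polynomials. Let $\Sigma$ be the set of nonzero differences of two
elements of the same $S_i$. The hyperplanes $\{w:w(b)=0\}$, $b\in\Sigma$, cut
$\Hom(L,\RR)$ into open chambers. A chamber is determined by the set $\Sigma^+$
of those elements of $\Sigma$ which are positive on it. Call a chamber {\it good}
if
$$\supp f\subset Y+\Z_{\ge0}\Sigma^+\quad\hbox{for some finite }Y\subset L .$$

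We claim that a chamber is good if $\supp f$ is well ordered for some total group
order on $L$ whose positive elements in $\Sigma$ form $\Sigma^+$. Let $b_i$ be
the least element of $S_i$, and put
$$Y=\{\mu\in L:\ p_{ib_i}(\chi(e_i,\mu))=0\hbox{ for all }i\}.$$
By nondegeneracy the map $\mu\mapsto(\chi(e_i,\mu))_i$ is injective, so $Y$ is
finite. Let $\mu\in\supp f\setminus Y$. For a suitable $i$, the coefficient of
$x^{\mu+b_i}$ in (2.1) shows that $\mu-(b-b_i)\in\supp f$ for some
$b\in S_i\setminus\{b_i\}$. Here $b-b_i\in\Sigma^+$. This descent must stop, and
it can stop only in $Y$. The claim follows.

In particular the chamber of $v$ is good, and $\supp f$ lies in finitely many
cosets of $\La$.

2) Suppose that a good chamber has a facet in the hyperplane $w(a)=0$, where
$a\in\Sigma^+$ is not thin. We show that the chamber across this facet is good.

Choose $w$ in the interior of the facet with kernel exactly $\QQ a$. Then $w$ is
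positive on $\Sigma^+\setminus\QQ a$. So below any level of $w$ only finitely
many lines $\mu+\QQ a$ meet $\supp f$. It suffices to prove that every such line
meets $\supp f$ in a finite set. Indeed, we may then order $L$ first by $w$, and
next along the lines with $-a>0$, and apply the claim of step 1.

Suppose that $\ell$ is the lowest line with $\ell\cap\supp f$ infinite. After
subtracting finitely many monomials, we may assume that $f$ has no terms on lower
lines. Since $a$ is not thin, there are $\la_1,\la_2\in\La$ for which the numbers
$\beta_i=\chi(\la_i,a)$ are multiplicatively independent. Take
$\La_1\subset\La$ of rank $n-1$ with $\La_1\cap\QQ a=0$. Apply (E) to the group
generated by $\La_1\times0$, $(\la_1,-\la_1)$ and $(\la_2,-\la_2)$. This gives a
nontrivial relation
$$\sum_{b\in\La_1}x^b\,p_b(\sigma_{\la_1},\sigma_{\la_2})f=0 .$$
The map $w$ is injective on $\La_1$. Let $b$ minimize $w$ among the indices with
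$p_b\ne0$. The terms on the line $\ell+b$ give
$$p_b(\chi(\la_1,\mu),\chi(\la_2,\mu))=0\qquad\hbox{for all }
\mu\in\ell\cap\supp f .$$
Infinitely many of these $\mu$ have the form $\mu_0+ja$, with $\mu_0$ fixed and
$j\in\Z$. Thus a nontrivial sum $\sum c_{st}(\beta_1^s\beta_2^t)^j$ vanishes for
infinitely many $j$. No ratio of two different numbers $\beta_1^s\beta_2^t$ is a
root of unity. By the Skolem--Mahler--Lech theorem such a sum has only finitely
many integer zeros, a contradiction.

3) The points which have the same signs as $v$ on the thin elements of $\Sigma$
form a convex open set. By step 2, all chambers in this set are good. Let
$\xi\in\Hom(L,\RR)$ vanish on $\Theta$. For large $t$ the point $v+t\xi$ stays in
one of these chambers, and $\xi\ge0$ on its set $\Sigma^+$. So $\xi$ is bounded
below on $\supp f$, and the same is true of $-\xi$. Hence the image of $\supp f$
in $L/\Theta$ is bounded. Since $\supp f$ lies in finitely many cosets of $\La$,
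the theorem follows. $\Box$

\medskip
The proof applies with any lattice of $L$ in place of $\La$.

\sect{3. FORMAL EIGENVECTORS}

In this section the rank of $T'$ is arbitrary. Let $\cO$ be the valuation ring
of $F'$ and $\m$ its maximal ideal. An {\it $\cO$-form} of a finite dimensional
right $F'$-space is a finitely generated $\cO$-submodule which spans it. Such a
module is free.

\st{Proposition 3.1.} {\it A nonzero $T$--$F'$-bimodule of finite dimension over
$F'$ is a direct sum of subbimodules $U$ with the following properties.

{\rm a)} There are a linear map $g:L\to L'$ with
$\omega'(g\la,g\mu)=\omega(\la,\mu)$ and a lattice $\La_0\subset\La$ such that
$\theta_\la(u)=x^\la uy^{-g\la}$ is a representation of $\La_0$ on $U$.

{\rm b)} If $\omega$ is nondegenerate and $T'$ has rank $n$, then $g$ is
bijective, and $U$ is spanned over $F'$ by a finite dimensional $k$-subspace
stable under all $\theta_\la$.}

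\st{Proof.} We use induction on the dimension $r$. So we may assume that the
given bimodule $U$ is indecomposable.

1) Fix $i$ and put $X=x_i$. For $u\ne0$ take the relation
$X^du=\sum_{j<d}X^ju\,a_j$ with $d$ minimal, and put
$$s(u)=\min_j\frac{v(a_j)}{d-j}\in v(L').$$
For $\nu\in L'$ let $\theta(u)=Xuy^{-\nu}$. Then
$\theta^du=\sum_{j<d}\theta^j(u)b_j$ with $v(b_j)=v(a_j)-(d-j)v(\nu)$.
If $v(\nu)\le s(u)$, the module $\sum_{j<d}\theta^j(u)\cO$ is stable under
$\theta$. If $v(\nu)=s(u)$, then $\theta$ acts on its reduction modulo $\m$ by a
companion matrix which is not nilpotent. In that case the sequence $\theta^mu$,
$m\ge0$, is bounded and stays away from $0$. It follows that this happens for no
other $\nu$.

Choose $\nu$ so that $v(\nu)$ is the least value of $s$ on a basis of $U$. Adding
up the above modules for the basis vectors, we get a $\theta$-stable $\cO$-form.
In a basis of this form $\theta(u)=A\,\sigma(u)$, where $A\in M_r(\cO)$ and
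$\sigma={\rm Ad}\,y^\nu$. The reduction $\bar A\in M_r(k)$ is not nilpotent,
since otherwise $\theta^mu\to0$ for all $u$.

2) We show that $\bar A$ is invertible. Suppose that it is not. After a constant
change of basis and replacement of $\theta$ by $\theta^r$, the matrix $A$ has
blocks $A_{11},A_{12},A_{21},A_{22}$, where $A_{11}$ is invertible over $\cO$ and
the other blocks have entries in $\m$. The equations
$$Y_1=(A_{21}+A_{22}\sigma(Y_1))\,(A_{11}+A_{12}\sigma(Y_1))^{-1},$$
$$\sigma(Y_2)=A_{11}^{-1}\bigl(Y_2(A_{21}\sigma(Y_2)+A_{22})-A_{12}\bigr)$$
are fixed point equations for contractions on matrices over $\cO$. So they have
solutions, and these have entries in $\m$. The graphs $U_1=\{(w,Y_1w)\}$ and
$U_2=\{(Y_2w,w)\}$ are complementary and $\theta$-stable. On $U_1$ the matrix of
$\theta$ is invertible over $\cO$, and on $U_2$ it has entries in $\m$. Hence
$$U_1=\{u:\theta^{-m}u\hbox{ is bounded for }m\ge0\},\qquad
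U_2=\{u:\theta^mu\to0\}.$$
Each $x_j$ commutes with $\theta$ up to a scalar, so $U_1$ and $U_2$ are
subbimodules. This contradicts indecomposability.

3) Write $\theta_i,\nu_i$ for the operator and the vector obtained from $x_i$.
By step 2, $\theta_i$ is a bijection of an $\cO$-form. So $s(u)=v(\nu_i)$ for
every $u\ne0$. By step 1, $\sum_{m\ge0}\theta_i^mM$ is an $\cO$-form whenever $M$
is. The $\theta_i$ commute up to scalars:
$$\theta_i\theta_j=\zeta_{ij}\theta_j\theta_i,\qquad
\zeta_{ij}=\chi(e_i,e_j)/\chi'(\nu_i,\nu_j).$$
Taking $i=1,\dots,n$ in turn, we obtain an $\cO$-form $M$ stable under all
$\theta_i$. They are invertible on $M/M\m=k^r$. Otherwise the arguments above
would give $u\ne0$ with $\theta_i^mu\to0$. Determinants now show that
$\zeta_{ij}^r=1$. So the map $g:e_i\mapsto\nu_i$ preserves the forms, and
$\eps(\la,\mu)=\eps'(g\la,g\mu)$ on some lattice $\La_0$. This proves a).

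4) Under the assumptions of b), $g$ is injective and hence bijective. Choose a
basis of $M$. Take $\delta>0$ such that the matrices of the $\theta_\la$, for
$\la$ in a basis of $\La_0$, are constant modulo terms of valuation at least
$\delta$. Let $M_j$ consist of the vectors whose coordinates have valuation at
least $j\delta$. Then
$$M_j/M_{j+1}=\bigoplus_{j\delta\le v(\mu)<(j+1)\delta}k^ry^\mu .$$
The $\La_0$-module $k^ry^\mu$ is $M/M\m$ twisted by the character
$\la\mapsto\chi'(g\la,\mu)$. These characters are pairwise different. Thus each
$M/M_j$ is a locally finite $k[\La_0]$-module, and a given character $c$ occurs
in $k^ry^\mu$ for only finitely many $\mu$.

It follows that the generalized $c$-eigenspaces of the $M/M_j$ are finite
dimensional and stabilize as $j\to\infty$. Since $M$ is complete, their limit is
a finite dimensional stable subspace of $M$. It maps onto the generalized
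$c$-eigenspace of $M/M\m$. The sum of these subspaces, over the characters $c$
occurring in $M/M\m$, contains a basis of $M$. $\Box$

\sect{4. ELEMENTS OF FINITE TWISTED ADJOINT ACTION}

In this section $\omega$ is nondegenerate and $T'$ has rank $n$. The next
definition is a twisted form of the finite adjoint action of [P].

\st{Definition 4.1.} A {\it type} is a map $\gamma:C\to L'$ which is the
restriction of an isometry $L\to L'$. Let $V$ be a $T$--$D'$-bimodule. For a
sufficiently small lattice $C_0\subset C\cap\La$, the operators
$$\theta^\gamma_\la(u)=x^\la uy^{-\gamma\la}$$
form a representation of $C_0$ on $V$. We denote by $V^\gamma$ the space of
vectors whose orbit spans a finite dimensional space over $k$.

\medskip
The space $V^\gamma$ does not depend on $C_0$, and it is stable under $T$ and
$T'$.

\st{Theorem 4.2.} {\it If $V$ has finite dimension over $D'$, then
$V=\bigoplus_\gamma V^\gamma D'$.}

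\st{Proof.} 1) Apply Proposition 3.1, with left and right exchanged, to
$\Hom_{D'}(V,F')$. This space is spanned over $F'$ by finitely many finite
dimensional $k$-spaces $\Phi_j$. Each $\Phi_j$ is stable under the operators
$$(\theta_\la\varphi)(u)=y^{-g_j\la}\varphi(x^\la u),\qquad\la\in\La_0,$$
where $g_j$ is an isometry. We take one lattice $\La_0$ for all $j$, with
$g_j\La_0\subset\La'$. Put $\gamma_j=g_j|_C$. Let $V_j$ be the image of $V$ in
$\Hom_k(\Phi_j,F')$. It is a quotient of $V$ as a $T_{\La_0}$--$D'$-bimodule, and
$V$ embeds in $\bigoplus V_j$.

Let $u\in V$ be holonomic and $\varphi\in\Phi_j$. The formula
$$y^{g_j\la}\varphi(u)y^\mu=(\theta_{-\la}\varphi)(x^\la uy^\mu)$$
shows that the series $\varphi(u)$ is holonomic for the lattice $g_j\La_0$.
The thin vectors of $L'$ span $g_j\Theta$. By Theorem 2.3, the support of
$\varphi(u)$ lies in finitely many cosets of $g_j(\La_0\cap\Theta)$. As $C$ is
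orthogonal to $\Theta$, the series $\varphi(u)$ is a finite sum of common
eigenvectors of the ${\rm Ad}\,y^{\gamma_j\la}$, $\la\in C\cap\La_0$. Now
$$\varphi(\theta_\la^{\gamma_j}u)
=y^{\gamma_j\la}\,(\theta_\la\varphi)(u)\,y^{-\gamma_j\la}.$$
So the image of $u$ in $V_j$ lies in $V_j^{\gamma_j}$.

Let $V_\gamma$ be the image of $V$ in $\bigoplus_{\gamma_j=\gamma}V_j$.
By Proposition 2.2, $V_\gamma=(V_\gamma)^\gamma D'$.

2) Say that a finite dimensional $T_{\La_0}$--$D'$-bimodule has {\it slope}
$\gamma$ if, for each $\la\in C\cap\La_0$, all matrix entries of $x^{m\la}$ have
valuation at least $mv(\gamma\la)-{\rm const}$ for all $m\in\Z$. This property
does not depend on the basis, and it passes to subquotients. A bimodule $U$ with
$U=U^\gamma D'$ has slope $\gamma$, as one sees in a basis taken from $U^\gamma$.
A nonzero bimodule has at most one slope, because $x^{m\la}x^{-m\la}=1$ and $v$
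is injective.

Therefore different $V_\gamma$ have no common composition factor. Each of them
is a quotient of $V$. Comparing lengths, we see that the embedding
$V\to\bigoplus V_\gamma$ is onto. Finally $V^\gamma D'$ has slope $\gamma$, so it
lies in $V_\gamma$, and by step 1 it equals $V_\gamma$. $\Box$

\sect{5. MAIN THEOREM}

From now on $Q$ is of higher rank. Then $\omega$ is nondegenerate, since a line
in its radical would be a factor. Any two thin vectors $a,b$ are orthogonal.
Indeed, $a^\perp$ and $b^\perp$ are hyperplanes, and if $\omega(a,b)\ne0$, their
intersection is a complement to the plane $\QQ a+\QQ b$. Putting $J=C^\perp$, we
get
$$\Theta\subset J\subset C .$$
An isometry trivial on $C$ has the form $1+N$, where $N(C)=0$ and
$N(L)\subset J$. Any product of two such maps $N$ is zero, and the isometry
condition is linear in $N$. Hence
$$\hbox{the isometries trivial on $C$ form a $\QQ$-vector space.}\eqno(5.1)$$

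Let $B\supset D$ be a simple Artinian algebra of finite right dimension over $D$.
We use Theorem 4.2 with $T'=T$ and put $\cB=\bigoplus_\gamma B^\gamma$.
A character of a lattice in $C$ defines an element $c\in\Hom(C,\Gamma)$. Let
$\cB_{(\gamma,c)}$ be the sum of those generalized eigenspaces of $\theta^\gamma$
in $B^\gamma$ whose characters define $c$. The identity
$$\theta_\la^{\gamma'\gamma}(uu')
=\theta_\la^\gamma(u)\,\theta^{\gamma'}_{\gamma\la}(u')$$
shows that $\cB$ is an algebra graded by the group of pairs $(\gamma,c)$, with
$$(\gamma,c)(\gamma',c')=(\gamma'\gamma,\ c+c'\gamma).$$
The monomial $x^\mu$ has degree $(1,\omega(\cdot,\mu))$. This identifies $L/J$
with a subgroup of the grading group. Let $\bar\La$ be the image of $\La$ in it.

The graded algebra $\cB$ does not change if $\La$ is replaced by a smaller
lattice. So we may assume that the values of $\eps$ on $\La$ generate a torsion
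free group. Then $K=\Fract(T_{J\cap\La})$ is a field which commutes with
$T_{C\cap\La}$. The algebra $KT=\bigoplus_{\mu\in\bar\La}Kx^\mu$ is a graded
subalgebra of $\cB$. It is a graded division ring, that is, its nonzero
homogeneous elements are invertible.

\st{Lemma 5.1.} {\it The algebra $\cB$ has a finite homogeneous basis as a right
$KT$-module. It has no nontrivial graded ideals, and $B$ is its classical right
ring of fractions.}

\st{Proof.} We first check that an element of $D$ which is locally finite under
the $\sigma_\la$, $\la\in C_0$, lies in $KT$. On series these operators act
diagonally, and their characters separate the cosets of $J\cap\La$. So the
element is a finite sum of elements $x^\mu d$, where $d\in D$ has support in $J$.
Write $dp=p'$ with $p,p'\in T$ and $p\ne0$. Comparing the components in one coset
of $J$ gives $d\in K$.

Next, let $U$ be a $T_{C_0}$--$D$-bimodule of finite dimension over $D$. We claim
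that the graded $KT$-module $U^\gamma$ has rank at most $\dim_DU$. If
$U^\gamma\ne0$, it contains a common eigenvector $u$. Then $uD$ is a subbimodule,
and $(uD)^\gamma=uKT$ by the first paragraph. Moreover $U^\gamma/uKT$ embeds in
$(U/uD)^\gamma$. The claim follows by induction.

By this claim and Theorem 4.2, a homogeneous $KT$-basis of $\cB$ is a $D$-basis
of $B$. In particular, every element of $B$ has the form $bt^{-1}$ with
$b\in\cB$, $t\in T$. So $B$ is the ring of fractions of $\cB$.

Let $I\ne0$ be a graded ideal. The finite dimensional space $ID$ is stable under
left multiplication by $\cB$, hence by $D$, hence by $B=\cB D$. Also
$ID\cdot B\subset I\cB D=ID$. Thus $ID=B$. So $I$ has full rank over $KT$, and
$I=\cB$. $\Box$

\st{Lemma 5.2.} {\it Suppose that
\begin{quote}
$(*)$ a nonzero element of $B$ that commutes with $T_{\La_0}$ for some lattice
$\La_0\subset\La$ is invertible.
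\end{quote}
Then $\cB=M_t(\Delta)$ for a graded division ring $\Delta$. The support $G$ of
$\Delta$ is a group containing $\bar\La$ with finite index. Let $G_0$ be its
subgroup of pairs with $\gamma=1$, and $\Delta^0=\bigoplus_{g\in G_0}\Delta_g$.
Then $G_0$ is a lattice in $L/J$, and $\Fract(\Delta^0)\cong\Fract(A_{Q'})$ for
a matrix $Q'$ isogenous to $Q$.}

\st{Proof.} 1) By Lemma 5.1, $\cB$ is graded simple and graded right Artinian.
The graded Wedderburn theorem [NV, 2.10] presents such a ring as the endomorphism
ring of a finite dimensional graded space over a graded division ring. So the
component $\cB_1$ of trivial degree is semisimple. Its central idempotents are
fixed by $\sigma_\la$ for all $\la$ in some lattice. By $(*)$, $\cB_1$ is simple.
The graded space therefore has a basis of elements of one degree, and
$\cB=M_t(\Delta)$ with the entrywise grading.

Lemma 5.1 gives $[G:\bar\La]<\infty$. The group $G_0$ lies in the vector space
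$\Hom(C,\Gamma)$, so it is a lattice in $L/J$. Let $m$ be its rank. The ring
$\Delta^0$ is a crossed product of the skew field $\Delta_1$ with $\Z^m$, and
hence a Noetherian domain.

2) Let $Z$ be the center of $\cB_1$. Since $\cB_1$ has finite right dimension
over $K$, it satisfies a polynomial identity, and so it is finite over $Z$.
The operators $\sigma_\la$, $\la\in C\cap\La$, are right $K$-linear on $\cB_1$,
and their eigenvalues are roots of unity. After shrinking $\La$ they are
unipotent.

Then $\log\sigma_\la$ is a nilpotent derivation, so it vanishes on the field $Z$.
It equals ${\rm ad}\,b$ for a unique $b\in\cB_1$ of reduced trace zero, and $b$
is nilpotent. By uniqueness $b$ is fixed by all $\sigma_\mu$, $\mu\in\La$.
By $(*)$, $b=0$. Since $J\subset C$, we conclude that $K\subset Z$.

If $J=0$, then $K=Z=\Delta_1=k$. In this case $\Delta$ is a twisted group algebra
of $G$, and $\Delta^0$ is a quantum torus. Steps 3 and 4 are needed only for
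$J\ne0$.

3) The group $\La$ acts on the algebraic torus $X={\rm Spec}\,T_{J\cap\La}$ by
translations. By nondegeneracy these form a dense subgroup. So a proper invariant
closed subset of $X$ is empty. In particular, the normalization $X'$ of $X$ in
$Z$ has empty branch locus. Thus $X'\to X$ is a connected finite \'etale cover,
that is, an isogeny of tori.

The group $\La$ acts on $X'$ by a dense group of translations. Its eigenspaces
in $Z$ are the lines spanned by the characters of $X'$. Conjugation by
homogeneous units extends this action to the abelian group $G_0$. This group
preserves the eigenspaces, so it also acts by translations.

The Brauer class of $\Delta_1$ is invariant, so it has no ramification divisors
on $X'$. By purity [CS] it comes from ${\rm Br}(X')$. By [M], ${\rm Br}(X')$ is
generated by symbols of characters, and it is identified in this way with
$\bigwedge^2X'^*\otimes\QQ/\Z$, where $X'^*$ is the character lattice. We use the
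normal form of integral alternating matrices. In a suitable basis
$z_1,z_2,\dots$ of $X'^*$, our class is that of a tensor product $S$ of symbol
algebras $(z_{2i-1},z_{2i})_{\zeta_i}$ over $k[X']$. The algebra $S$ is a quantum
torus, hence a domain. So $\Delta_1\cong\Fract(S)$ over $Z$.

Every translation of $X'$ extends to a diagonal automorphism of $S$. By the
Skolem--Noether theorem there are homogeneous units $t_1,\dots,t_m\in\Delta^0$
which act diagonally on $S$ and whose degrees form a basis of $G_0$. Their
ordered products satisfy $t^gt^h=\alpha(g,h)t^{g+h}$ for a cocycle $\alpha$ with
values in $Z^*$.

4) We show that the class of $\alpha$ in $H^2(G_0,Z^*/k^*)$ is zero. Lift
$\bar\La$ to a direct summand of $\La$, and write $x^\la=b_\la t^\la$ with
$b_\la\in\cB_1^*$. Then
$$b_\la\cdot t^\la b_\mu(t^\la)^{-1}\cdot\alpha(\la,\mu)\in k^*b_{\la+\mu}.$$
Reduced norms show that the class has finite order on $\bar\La$. By transfer it
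has finite order on $G_0$.

On the other hand, fix a total group order on $X'^*$. The leading exponent and
the divisor of a function give an isomorphism of $G_0$-modules
$Z^*/k^*\cong X'^*\oplus{\rm Div}(X')$. The right side is a direct sum of modules
$\Z[G_0/H]$. By Poincar\'e duality and Shapiro's lemma,
$$H^2(G_0,\Z[G_0/H])=H_{m-2}(H,\Z),$$
and this group is torsion free. So the class is zero.

After multiplying the $t_i$ by elements of $Z^*$, we may assume that they commute
up to scalars. Then $S$ and the $t_i^{\pm1}$ generate a quantum torus $T'$ of
rank $n$, with $D'=\Fract(\Delta^0)$.

5) The inclusion $T\subset M_t(\Delta^0)$ makes $F'^t$ a $T$--$F'$-bimodule.
Proposition 3.1 gives an isometry $L\to L'$. $\Box$

\st{Main Theorem.} {\it Let $Q$ be of higher rank, and let $E$ be a skew field
commensurable with $D=\Fract(A_Q)$.

{\rm 1)} There are a matrix $Q'$ isogenous to $Q$, a finite group $P$ of
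isometries of $(L,\omega)$ and an integer $s\ge1$ such that $M_s(E)$ is
isomorphic to a crossed product $\Fract(A_{Q'})*P$.

{\rm 2)} If there are no thin vectors, this crossed product can be taken to be
the ring of fractions of a twisted group algebra over $k$ of an $n$-dimensional
crystallographic group with point group $P$.

{\rm 3)} Suppose that there are no thin vectors, that $Q$ is indecomposable, and
that $E$ is a finite extension of $D$. Then $E=\Fract(T')$ for a quantum torus
$T'\supset T$ of rank $n$ in which $x_1,\dots,x_n$ are monomials. In particular,
$E$ is a skew field of twisted rational functions, and it is an abelian Galois
extension of $D$.}

\st{Proof.} The statements are invariant under passage to opposite algebras. So
we assume that $M_r(E)$ has finite right dimension over $D$.

Consider the nonzero $E$-subspaces of $E^r$ which are stable under $T_{\La_0}$
for some lattice $\La_0\subset\La$. Choose one of least dimension, call it $V$,
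and replace $\La$ by the corresponding lattice. Then $V$ is stable under $D$.
The algebra $B=\End_E(V)$ is a subquotient of $M_r(E)$ as a right $D$-space, so
its dimension is finite. The kernel of an element commuting with some
$T_{\La_0}$ is a stable subspace. Hence $B$ satisfies $(*)$.

Apply Lemma 5.2 and put $P=G/G_0$. This is a finite group of automorphisms of
$C$ induced by isometries. By (5.1) it lifts to a group of isometries of $L$,
because $H^2$ of a finite group with values in a $\QQ$-vector space is zero.

We have $\Delta=\Delta^0*P$. Inverting the nonzero elements of $\Delta^0$ gives
the Artinian ring $\Fract(\Delta^0)*P$. By Lemma 5.1,
$$B\cong M_t\bigl(\Fract(\Delta^0)*P\bigr).$$
Since $B$ is a matrix ring over $E$, this proves 1).

If there are no thin vectors, then $C=L$ and $J=0$. The ring $\Delta$ is a
twisted group algebra of $G$, and $P$ acts faithfully on the lattice
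$G_0\subset L$. This proves 2).

In case 3) we have $B=E$, so $\cB=\Delta$ is a domain. As $k$ is algebraically
closed, $G$ is torsion free. Suppose that $1\ne\gamma\in P$. The decomposition
$L=\ker(\gamma-1)\oplus{\rm im}(\gamma-1)$ is orthogonal. Since $Q$ is
indecomposable, $\gamma$ fixes no nonzero vector. Let $g\in G$ lie over $\gamma$.
The element $g^{|P|}\in G_0$ is fixed by $\gamma$, so it is trivial. This is a
contradiction.

Thus $G=G_0$, and $T'=\Delta$ is a quantum torus. The monomials of the original
torus $T$ are homogeneous in $\cB$, so they are monomials of $T'$. For the
original $\La$, the skew field $D$ is the fixed field of the group
$\Hom(G/\La,k^*)$ acting diagonally on $T'$. $\Box$

\st{Corollary 5.3.} {\it Let $Q$ be of higher rank, and let $R\supset A_Q$ be a
finitely generated domain with $\GK R<n+1$. Then the Main Theorem applies to
$E=\Fract(R)$. If $Q$ is indecomposable and has no thin vectors, then
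$\Fract(R)\cong\Fract(A_{Q'})$ with $Q'$ isogenous to $Q$.}

\st{Proof.} We recall the argument of [BK]. A domain of finite dimension is an
Ore domain. Let $U\ni1$ be a finite dimensional generating subspace of $R$.
Suppose that the chain of spaces $U^jD$ does not stop. Then there are elements
$u_j\in U^j$ which are right independent over $D$. The products $u_jx^\la$,
$\la\in\Z_{\ge0}^n$, give $\GK R\ge n+1$, a contradiction. So $RD$ has finite
right dimension over $D$. It is stable under left multiplication by $R$, hence by
$E$. Therefore $E=RD$. $\Box$

\medskip
The units of $T$ are the scalar multiples of monomials. So an automorphism of $T$
has the form $x^\la\mapsto c_\la x^{g\la}$, where $g$ is an isometry. It is
{\it diagonal} if $g=1$. The next result shows that the group $P$ cannot be
omitted from the Main Theorem.

\st{Corollary 5.4.} {\it Let $Q$ be of higher rank, and let $H$ be a finite group
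of automorphisms of $T$. Then $D^H$ is a skew field of twisted rational functions
if and only if $H$ acts diagonally.}

\st{Proof.} For a diagonal action, $D^H$ is generated by the invariant monomials.

Conversely, let $E=D^H=\Fract(T')$. The right $E$-space $V=D$ is finite
dimensional. By the density theorem $\End_E(V)$ is spanned over $D$ by $H$. The
center of $D$ is $k$, so the tensor product of $D$ with the center of $E$ embeds
in $\End_E(V)$. Hence the center of $E$ is finite over $k$, and so equals $k$.
It follows that $\omega'$ is nondegenerate. Apply Proposition 3.1 a) to
$V\otimes_EF'$, and then to the $T'$--$F$-bimodule $F$. This gives injections
$L\to L'$ and $L'\to L$. So $T'$ has rank $n$.

By Theorem 4.2, $V=\bigoplus V^\gamma E$. The summands are left ideals of $D$, so
only one type $\gamma$ occurs. An element of $H$ with linear part $g$ maps
$V^\gamma$ onto $V^{\gamma g^{-1}}$. Thus $g$ is trivial on $C$. It has finite
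order, so $g=1$ by (5.1). $\Box$

\sect{6. EXAMPLES}

\st{Example 1. Independent parameters.}
Let $n\ge3$, and let the $q_{ij}$, $i<j$, be multiplicatively independent. Then
$\omega(\la,\mu)=\la\wedge\mu\in\bigwedge^2L\subset\Gamma$. There are no thin
vectors, $Q$ is indecomposable, and the only isometries are $\pm1$. If
$P=\{\pm1\}$, a homogeneous unit over $-1$ has scalar square. After rescaling, its
square is $1$ and it acts by $\iota:y_i\mapsto y_i^{-1}$. So the skew fields
commensurable with $D$ are exactly
$$\Fract(A_{Q'})\qquad\hbox{and}\qquad\Fract(A_{Q'})^\iota ,$$
with $Q'$ isogenous to $Q$. All finite extensions of $D$ are of the first kind.
By Corollary 5.4, those of the second kind are not skew fields of twisted
rational functions. Thus L\"uroth's theorem fails for subfields of finite index
in $D$, and these are the only exceptions. For the automorphisms of $D$, and for
finite group actions with these parameters, see [A], [AW].

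\st{Example 2. Two parameters.}
Let $p,q$ be multiplicatively independent and let $n\ge4$ be even. Put
$q_{ij}=p^{a_{ij}}q^{b_{ij}}$, where $a,b$ are integral skew symmetric matrices.
Suppose that the binary form ${\rm Pf}(sa+tb)$ is irreducible over $\QQ$.
A thin vector would lie in the kernel of a nonzero rational combination of $a$
and $b$, and would give a linear factor of this form. An orthogonal decomposition
of $L$ would also factor it. So all parts of the Main Theorem apply. For instance,
$$q_{12}=q_{34}=p,\quad q_{13}=q,\quad q_{24}=q^2,\quad q_{14}=q_{23}=1$$
gives the form $s^2-2t^2$.

\st{Example 3. Quantum Weyl algebra.}
Consider $A_{P,Q,c}(m)$, $m\ge2$, in the notation of [P, Example 2]. Let $c$ and
the $q_{ij}$, $i<j$, be multiplicatively independent. Its skew field of fractions
has the twisted generators $X_i,Y_i$ given there. Put
$z_i=X_iY_i(X_{i+1}Y_{i+1})^{-1}$ for $i<m$, and $z_m=X_mY_m$. Then
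$$X_iX_j=q_{ij}^{-1}X_jX_i,\qquad z_iX_j=c^{-\delta_{ij}}X_jz_i,\qquad
z_iz_j=z_jz_i .$$
The form is nondegenerate. Take a monomial in the $X$'s and $z$'s that involves
$X_i$. Its commutation factors with $z_i$ and with $X_j$, $j\ne i$, are
independent. So the thin vectors involve only the $z$'s, and they are pairwise
orthogonal. A factor of dimension two would contain two nonorthogonal thin
vectors. Hence the matrix is of higher rank, and part 1) of the Main Theorem
applies to every skew field commensurable with $\Fract(A_{P,Q,c}(m))$.

\st{Example 4. Factors of dimension one and two.}
For $n=1$, the function field of every curve is a finite extension of $D=k(x)$,
so part 1) fails. For the quantum plane, the fixed field of
$x_i\mapsto x_i^{-1}$ is isomorphic to $D$ ([SV, 13.6], see also [F]). So
Corollary 5.4 fails there. We do not know whether part 1) remains true when
factors of dimension two are allowed.

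\st{Acknowledgments.}
Several ideas used above come from earlier work. The computation of Ext in
Proposition 2.2 is a form of the bimodule duality with which Lauritzen and
Thomsen [LT] compare left and right indices in $D$. Theorem 2.3 is a relative, in
several noncommuting variables, of the theorem of B\'ezivin and Boutabaa on series
satisfying two independent $q$-difference equations [BB], [SS]. The use of
chambers follows the spirit of the geometric invariant of Brookes and Groves, who
used it to decompose quantum tori having strongly holonomic modules [BG].
Proposition 3.1 adapts the classical slope decomposition of difference modules.
Formal conjugation to monomials appears for the quantum plane in [AC]. The plan of
finding all finite bimodules first is borrowed from the theory of
${\rm II}_1$ factors [V]. Coverings of $C^*$-algebraic quantum tori, defined by
free group actions, were studied in [SW].

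\end{document}
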